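\documentclass[11pt,a4paper]{amsart}

\usepackage{a4wide}
\usepackage{amsfonts,amsthm,amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{lem}{Lemma}[section]
\newtheorem{thm}[lem]{Theorem}
\newtheorem*{ThmA}{Theorem A}
\newtheorem*{ThmB}{Theorem B}
\newtheorem*{ThmC}{Theorem C}
\newtheorem*{ThmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}

\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\wind}{wind}
\newcommand{\C}{\mathbb C}
\newcommand{\D}{\mathbb D}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\bd}{\partial}
\newcommand{\I}{\mathcal I}

\begin{document}

\title{Escaping points in the boundaries of unbounded Fatou components}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $U$ be a periodic Fatou component of a transcendental entire function, other than a Siegel disc. We prove that the boundary of $U$ contains an escaping point if and only if $U$ is unbounded. Nothing is assumed about the degree on $U$, the singular values, the growth of the function or the accessibility of infinity. For attracting and parabolic basins this answers a question stated by Jov\'e and Fagella, and for Baker domains a question of Rippon and Stallard. More precisely, either the escaping boundary points form a set of Hausdorff dimension at least one, or one of them is fast escaping. We also show that the prime end impressions of a basin are pairwise disjoint in the plane whenever its complement contains a curve to infinity.
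\end{abstract}

\maketitle

\section{Introduction and statement of the results}

Let $f:\C\to\C$ be a transcendental entire function. Its \emph{Fatou set} is the largest open set on which the iterates $f^n$ form a normal family, and its \emph{escaping set} is
\[
\I(f)=\{z\in\C: f^n(z)\to\infty \text{ as } n\to\infty\}.
\]
A periodic component $U$ of the Fatou set is an (immediate) attracting or parabolic basin, a Siegel disc or a Baker domain, and in the last case $U\subset\I(f)$. Eremenko \cite{Ere} proved that the Julia set always meets $\I(f)$. This paper concerns the corresponding problem for $\bd U$: \emph{if $U$ is unbounded, does its boundary contain an escaping point?} The question was asked for Baker domains by Rippon and Stallard \cite{RS18}. Jov\'e and Fagella \cite[Section~1]{JF} state it as an open problem for the unbounded components with recurrent boundary dynamics, which include all unbounded basins.

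The main tool so far has been the harmonic measure of $U$. Almost every boundary point escapes if $U$ is a univalent Baker domain \cite{RS18}. Bara\'nski, Fagella, Jarque and Karpi\'nska \cite{BFJK} extended this to hyperbolic and simply parabolic Baker domains of finite degree. They also found the limit of the method: for doubly parabolic domains of finite degree the escaping boundary points have harmonic measure zero. The same holds for all attracting and parabolic basins (see \cite{DM,JF}). For the Baker domains of $z+e^{-z}$, no escaping boundary point is even accessible \cite{FJ}. In these situations escaping boundary points have been found under hypotheses which give control of inverse branches, for instance for some families of hyperbolic maps \cite{BKZ,BDi}, or when infinity is accessible from $U$ and the postsingular set is suitably separated from $\bd U$ \cite[Theorem~D]{JF}.

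We show that no such hypothesis is needed.

\begin{ThmA}
Let $f$ be a transcendental entire function and let $U$ be an attracting basin, a parabolic basin or a Baker domain of $f$, of any period. Then $\bd U\cap\I(f)\neq\emptyset$ if and only if $U$ is unbounded.
\end{ThmA}

This is a consequence of the following more precise statement. Fast escaping points are recalled in Section~\ref{sec:prelim}.

\begin{ThmB}
Let $U$ be as in Theorem~{\rm A} and unbounded. If $U$ or $\C\setminus U$ contains a curve to infinity, then $\bd U\cap\I(f)$ has Hausdorff dimension at least $1$. Otherwise, $\bd U$ contains a fast escaping point.
\end{ThmB}

\begin{rem}
The bound $1$ is sharp. It is attained by the attracting basins of period larger than one of exponential maps \cite{BKZ}. Our method says nothing about unbounded Siegel discs, for which we leave the question open.
\end{rem}

For a general basin we can assume neither that infinity is accessible, nor that inverse branches exist near the boundary. The next two theorems deal with these two difficulties. The first one separates the parts of $U$ which go far away. When infinity is accessible from $U$, its conclusion was proved in \cite[Theorem~A]{JF} by cutting the plane along accesses to infinity.

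\begin{ThmC}
Let $U$ be an invariant attracting or parabolic basin of a transcendental entire function, and let $\varphi:\D\to U$ be a Riemann map. If $\C\setminus U$ contains a curve to infinity, then the impressions of distinct prime ends of $U$ have no common point in $\C$. Equivalently, $\varphi^{-1}$ extends continuously to the closure of $U$ in $\C$.
\end{ThmC}

The second one is the source of escaping points. It concerns the following configuration.

\begin{defn}[{\bf Fan}]\label{def:fan}
Let $\gamma:[-\infty,0]\to\C$ be a Jordan arc, analytic on $(-\infty,0]$, with $f(\gamma(s-1))=\gamma(s)$, and put $a=\gamma(-\infty)$. A \emph{fan} along $\gamma$ is a sequence of pairwise disjoint simple curves to infinity $T_k:[0,\infty)\to\C$, $k\ge0$, such that:
\begin{itemize}
\item[(F1)] $f\circ T_{k+1}=T_k$,
\item[(F2)] $T_k$ meets $\gamma$ only at $T_k(0)=\gamma(-k)$, and all $T_k$ leave $\gamma$ on the same side,
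\item[(F3)] $T_k\to a$ locally uniformly on $[0,\infty)$,
\item[(F4)] the \emph{limit set} $L=\bigcap_{n}\overline{\bigcup_{k\ge n}T_k}\subset\C$ meets $T_0\cup\gamma$ only at $a$.
\end{itemize}
Let $\Omega_k$ be the Jordan domain on that side of $\gamma$ bounded by $T_k$, $T_{k+1}$, $\gamma([-k-1,-k])$ and $\infty$. The \emph{domain of the fan} is $V=V_0$, where
\[
V_k=\bigcup_{i\ge k}\Omega_i\cup\bigcup_{i>k}T_i((0,\infty)).
\]
\end{defn}

\begin{ThmD}
For every fan of a transcendental entire function $f$, the set $L\cap\I(f)$ has positive harmonic measure in the domain of the fan.
\end{ThmD}

Thus escaping points are again typical for a harmonic measure, but for that of $V$ instead of $U$. The proof ends with an area estimate in the spirit of \cite{RS18,BFJK}. The main work comes before it, since $V$ is not invariant and its closure may contain any number of singular values. We use the argument principle to show that, nevertheless, all deep fjords of $V$ can be pulled back univalently.

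Section~\ref{sec:prelim} collects the known results we use. Theorem~C is proved in Section~\ref{sec:C} and Theorem~D in Section~\ref{sec:D}. In Section~\ref{sec:AB} we construct a fan attached to $U$ and deduce Theorems~A and~B.

\section{Preliminaries}\label{sec:prelim}

\subsection*{Notation}
Closures and boundaries are taken in $\C$. We write $\D(z,r)$ for Euclidean discs, $\D$ for the unit disc and $\HH$ for the upper half-plane. A \emph{curve to infinity} is a continuous map $[0,\infty)\to\C$ tending to $\infty$. The winding number of a closed curve $\ell$ about $y$ is $\wind(\ell,y)$. By the argument principle,
\begin{equation}\label{eq:arg}
\wind(f\circ\ell,y)=\sum_{f(z)=y}\wind(\ell,z)\qquad\text{for } y\notin f(\ell),
\end{equation}
where preimages are counted with multiplicity. Note that $\I(f^n)=\I(f)$ for all $n\ge 1$.

\subsection*{Boundary behaviour of conformal maps}
We use the following facts freely (see \cite{Pom,GM}). A conformal map of $\D$ has finite angular limits almost everywhere, and each value is an angular limit only on a set of measure zero. If a curve in the image lands at a boundary point, possibly $\infty$, then its preimage ends at a single point of $\bd\D$, and the angular limit there is the landing point. Crosscuts of small diameter have preimages of small diameter. By Makarov's Theorem, a set of positive harmonic measure in a simply connected domain has Hausdorff dimension at least $1$.

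\subsection*{Curves and their lifts}
By the Gross Star Theorem (see \cite[Chapter~XI]{Nev}), a branch of the inverse of an entire function, defined near a point $q$, continues analytically along almost every ray from $q$. Applying it to one segment at a time gives the following.

\begin{lem}\label{lem:lift}
Let $h$ be entire, let $h'(w)\neq0$, and let $\pi$ be a polygonal curve starting at $h(w)$, finite or tending to infinity. After moving the vertices of $\pi$ other than the first one by arbitrarily small amounts, $\pi$ has a lift under $h$ starting at $w$.
\end{lem}

\begin{lem}\label{lem:konig}
If an open set contains a closed, connected and unbounded set $Z$, then its component containing $Z$ contains a curve to infinity.
\end{lem}

To see this, cover $Z$ by a locally finite family of discs of radius at most $1$, centred on $Z$ and lying in the open set, and apply K\"onig's Lemma to their intersection graph.

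\subsection*{Fatou components}
Let $U$ be an invariant Fatou component of a transcendental entire function $f$. Then $U$ is simply connected \cite{Bak}, and for a Riemann map $\varphi:\D\to U$ the map $g=\varphi^{-1}\circ f\circ\varphi$ is an inner function. In an attracting or parabolic basin the hyperbolic distance between any two orbits tends to zero. Since an injective inner function is a hyperbolic isometry, $f$ is not injective on a basin. Every Baker domain contains a curve to infinity.

Let $\mathcal J(g)$ be the set of points of $\bd\D$ having no neighbourhood on which the iterates of $g$, extended by reflection, are defined and form a normal family.

\begin{thm}\label{thm:known}
Suppose that $U$ is unbounded.
\begin{itemize}
\item[\rm(a)] {\rm(\cite{BW})} If $U$ is an attracting or parabolic basin, then $\varphi$ is unbounded near every point of $\bd\D$.
\item[\rm(b)] {\rm(\cite{BD,Bar}, see also \cite[Section~1]{Jov2})} If $U$ contains a curve to infinity and $f$ is not injective on $U$, then $\mathcal J(g)$ lies in the closure of the set of points where $\varphi$ has radial limit $\infty$.
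\item[\rm(c)] {\rm(\cite[Theorem~1.1]{RS18})} If $U$ is a Baker domain on which $f$ is injective, then $\I(f)\cap\bd U$ has full harmonic measure.
\end{itemize}
\end{thm}

Let $M(r)=\max_{|z|=r}|f(z)|$. For large $R$, the set
\[
A_R(f)=\{z:|f^n(z)|\ge M^n(R)\text{ for all }n\ge0\}
\]
is closed and lies in $\I(f)$. Its points and their iterated preimages are called \emph{fast escaping}.

\begin{thm}[\cite{RS12}]\label{thm:fast}
The set $A_R(f)$ is non-empty and all its components are unbounded.
\end{thm}

\subsection*{Ergodic theory}
We need one result from Pesin theory.

\begin{thm}[{\cite[Lemma~1]{PZ}}]\label{thm:pesin}
Let $S$ be an ergodic automorphism of a probability space $(X,\mu)$, and let $x$ be a measurable map from $X$ to a compact $f$-invariant subset of $\C$, such that $x\circ S=f\circ x$ and $\int\log|f'\circ x|\,d\mu>0$. Then for almost every $\alpha\in X$ there exist $r>0$ and univalent branches $F_n$ of $f^{-n}$ on $\D(x(\alpha),r)$, such that $F_n(x(\alpha))=x(S^{-n}\alpha)$ and $F_n'\to0$ uniformly.
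\end{thm}

\section{Proof of Theorem~C}\label{sec:C}

In this section $U$ is an invariant attracting or parabolic basin and $B\subset\C\setminus U$ is a curve to infinity, which we may assume to be simple. We first show that $U$ cannot wind many times around its own boundary. The reason is that $f$ would double the number of turns.

\begin{lem}\label{lem:twist}
Given a countable set $P$, there exist an accessible point $x_0\in\bd U\setminus P$ and a constant $C_0$ with the following property. Every point $z\ne x_0$ has a neighbourhood such that $|\wind(\ell,x_0)|\le C_0$ for all closed curves $\ell$ formed by a path in $U$ and a path in this neighbourhood.
\end{lem}

\begin{proof}
The points of $U$ with two distinct non-critical preimages in $U$ form a non-empty open set. Choose $q$ in this set such that the rays from $q$ which meet $\bd U$ have positive measure. By the Gross Star Theorem, we can choose one of these rays so that both inverse branches continue along it, and so that its first point $x_0$ in $\bd U$ is neither fixed nor in $P$. Then $x_0$ has two distinct preimages $x',x''\in\bd U$, and each of them is joined to $x_0$ by a piecewise analytic crosscut of $U$.

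Let $\Lambda$ be a simple curve from $x_0$ to infinity, consisting of a finite polygonal arc $\Lambda_0$ disjoint from $f^{-1}(x_0)$, followed by a tail of $B$. Take an orientation-preserving homeomorphism $h$ of $\C$ with $h(\Lambda)=[0,\infty)$. For a path $\beta$ in $\C\setminus\{x_0\}$, let $\Delta(\beta)$ be the increment of $\frac1{2\pi}\arg h$ along $\beta$. For closed curves this is the winding number about $x_0$. Since $|\Delta|\le1$ for paths in a small neighbourhood of $z\neq x_0$, it suffices to show that $\Delta$ is bounded on paths in $U$.

Suppose that a path in $U$ has $\Delta\ge M+1$, where $M$ is a large integer. Passing to a subpath and erasing the loops of its image under $\log h$, we get a path $\beta$ such that $\log h\circ\beta$ is a crosscut of the strip $\{0<\operatorname{Im}\zeta<2\pi M\}$, going from the lower edge to the upper one. The endpoints of $\beta$ lie in $\Lambda\cap U\subset\Lambda_0$. Close $\beta$ along $\Lambda_0$ to a curve $\ell$. Then $\wind(\ell,x_0)=M$, and
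\begin{equation}\label{eq:pos}
\wind(\ell,y)\ge0\qquad\text{for all }y\in f^{-1}(x_0).
\end{equation}
Indeed, for $y\notin\Lambda$ this winding number counts the solutions of $e^\zeta=h(y)$ in the strip to the left of the crosscut, while for $y\in\Lambda\setminus\Lambda_0$ it is zero.

Below, $C$ and $C'$ do not depend on $\beta$ or $M$. The function $\arg\frac{z-x'}{z-x_0}$ has a bounded branch on the complement of the crosscut joining $x_0$ to $x'$. This crosscut divides $U$ into two parts, so the branches of the function on $U$ are bounded too. Its increments along subarcs of $\Lambda_0\setminus\{x_0\}$ are also bounded. Hence $\wind(\ell,x')\ge M-C$, and similarly for $x''$. By \eqref{eq:arg} and \eqref{eq:pos}, we have $\wind(f\circ\ell,x_0)\ge2M-2C$. Since $f(\Lambda_0)$ is a compact curve avoiding $x_0$, we get
\[
\Delta(f\circ\beta)\ge2M-C'\ge M+2,
\]
if $M$ is large enough. Repeating the argument, we find paths in $f^n(\beta)$ with $\Delta\to\infty$. This is impossible, because $f^n(\beta)$ converges to a fixed point, which is different from $x_0$.
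\end{proof}

\begin{proof}[Proof of Theorem~\rm C]
Suppose that $z_*\in\bd U$ belongs to the cluster sets of $\varphi$ at two distinct points $\zeta,\zeta'\in\bd\D$. Apply Lemma~\ref{lem:twist} with $P$ equal to the orbit of $z_*$, and fix an integer $K>C_0+1$.

The harmonic measure $\omega$ of $U$ has no atoms. So there are pairwise disjoint compact sets $E_1,\dots,E_{2K}\subset\bd U\setminus\{z_*\}$ of positive harmonic measure, such that the first $K$ consist of radial limits of $\varphi$ at points of one component of $\bd\D\setminus\{\zeta,\zeta'\}$, and the last $K$ of radial limits at points of the other. Choose $w_i\in U$ with $\omega(w_i,E_i)>1-\frac1{4K}$. By L\"owner's Lemma,
\[
\omega(f^N(w_i),f^N(E_i))>1-\tfrac1{4K}\qquad\text{for all }N.
\]
The hyperbolic distances between the points $f^N(w_i)$ tend to zero. By Harnack's inequality we can therefore fix $N$ such that $\omega(f^N(w_1),f^N(E_i))>1-\frac1{2K}$ for all $i$. Then $\bigcap_i f^N(E_i)$ has positive harmonic measure, so it contains an accessible point $x\notin\{x_0,f^N(z_*)\}$. Choose $y_i\in E_i$ with $f^N(y_i)=x$, and let $R_i$ be the image under $\varphi$ of a radius as above which lands at $y_i$.

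Let $D$ be a small closed disc around $z_*$, disjoint from all $\overline{R_i}$. There are radii ending arbitrarily close to $\zeta$ and to $\zeta'$ whose images meet $D$. Follow these two images from $\varphi(0)$ until they first meet $D$, and join their endpoints by a chord. We obtain a Jordan curve $\ell$, which we orient positively. Each $\overline{R_i}$ meets $\ell$ only at $\varphi(0)$, and the two groups of $K$ curves leave $\ell$ on opposite sides. Hence $K$ of the points $y_i$ lie inside $\ell$, and \eqref{eq:arg} gives
\[
\wind(f^N\circ\ell,x)\ge K.
\]

On the other hand, fix a crosscut of $U$ from $x_0$ to $x$. If $D$ is small, then $f^N(D)$ avoids its closure. A path in $U$ has intersection number $0$ or $\pm1$ with a crosscut. So, by Lemma~\ref{lem:twist},
\[
\wind(f^N\circ\ell,x)\le\wind(f^N\circ\ell,x_0)+1\le C_0+1<K
\]
for small $D$. This contradiction ends the proof.
\end{proof}

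\section{Proof of Theorem~D}\label{sec:D}

Consider a fan as in Definition~\ref{def:fan}. The domains $\Omega_k$ are pairwise disjoint and contain no points of $\gamma$ or of the curves $T_i$. Each $V_k$ is an increasing union of Jordan domains, so it is simply connected. Moreover,
\begin{equation}\label{eq:bd}
f(L)\subset L,\qquad L\cap V=\emptyset,\qquad \bd V_k\subset T_k\cup\gamma\cup L .
\end{equation}
By (F4), the set $(T_0\cup\gamma)\setminus\{a\}$ is a free boundary arc of $V$, approached by $V$ from one side only, and its ends $a$ and $\infty$ are distinct. Hence there is a conformal or anticonformal map $\chi:\HH\to V$ under which $(-\infty,-1]$ corresponds to $T_0$ and $[-1,0)$ to $\gamma\setminus\{a\}$.

We identify $V$ with $\HH$ by means of $\chi$. We say that a curve in $V$ \emph{ends at} a point of $\R\cup\{\infty\}$ when the limit is taken in $\HH$, and that it \emph{lands at} a point when the limit is taken in the dynamical plane. For $k\ge1$, the curve $T_k$ is a crosscut of $\HH$ from a point of $(-1,0)$ to $\infty$, and $V_k$ is the side of it adjacent to $[0,\infty)$. Every compact subset of $\HH\cup(-\infty,0)$ meets only finitely many of the sets $V_k\cup T_k$.

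For $x>1$, let $\sigma_x$ be the semicircle from $-x\in T_0$ to $x$. We call $x$ \emph{regular} if $\sigma_x$ contains no critical value of $f$ and lands at a finite point $e_x\neq a$. Almost every $x>1$ is regular, and then $e_x\in L$. We write $\overline{\sigma}_x=\sigma_x\cup\{e_x\}$. If $l(x)$ is the spherical length of $\chi(\sigma_x)$, then $\int_1^\infty l(x)^2\,dx/x<\infty$ by the Cauchy--Schwarz inequality. Since $\chi(-x)\to\infty$, we conclude that
\begin{equation}\label{eq:far}
\text{every compact subset of $\C$ is disjoint from $\overline\sigma_x$ for some regular $x$.}
\end{equation}

The first step is to define the dynamics on the positive axis.

\begin{lem}\label{lem:G}
The map $G=\chi^{-1}\circ f\circ\chi$ is defined in a neighbourhood of $(0,\infty)$ in $\HH$ and extends analytically across $(0,\infty)$, which it maps into itself with $G'>0$. Moreover, there exists $x_*>1$ such that $G(x)>x$ for all $x\ge x_*$.
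\end{lem}

\begin{proof}
Let $k\ge1$ and let $\nu$ be a crosscut of $V_{k+1}$ from a point of $T_{k+1}$ to a point of $[0,\infty)$. Denote by $Q(\nu)$ the component of $V_{k+1}\setminus\nu$ adjacent to $\gamma$. For $l>k$, let $Q_l$ be the Jordan domain bounded by arcs of $T_{k+1}$, $\gamma$, $T_{l+1}$, and by $\nu$ up to its first intersection with $T_{l+1}$. It is bounded in the plane, and every compact subset of $Q(\nu)$ lies in $Q_l$ for large $l$. The curve $f(\bd Q_l)$ consists of a part of $f(\nu)$ and a path in $T_k\cup\gamma\cup T_l$. We make three observations.

\begin{itemize}
\item[(a)] \emph{If $j<k$ and $f(\nu)\subset V_j$, then $f(Q(\nu))\subset V_j$.} Indeed, $f(\bd Q_l)$ is contractible in $V_j\cup\gamma$. By the argument principle, the open set $f(Q_l)$ lies in $V_j\cup\gamma$, and hence in $V_j$.

\item[(b)] \emph{If $x$ is regular and $f(\nu)$ avoids $\overline\sigma_x\cup T_0$, then $Q(\nu)$ contains no preimage of a point of $T_0$ and at most one preimage of $e_x$, counted with multiplicity.} Indeed, $f(\bd Q_l)$ avoids the unbounded curve $T_0$, and its intersection number with the crosscut $\sigma_x$ is $0$ or $\pm1$.

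\item[(c)] \emph{In the situation of {\rm(b)}, let $\zeta\in Q(\nu)$ and $f(\zeta)\in\sigma_x$. Then the lift of $\sigma_x$ through $\zeta$ continues in both directions within $Q(\nu)$ as long as it does not meet $T_{k+1}$. In the direction of $T_0$ it does meet $T_{k+1}$, at a point preceding the start of $\nu$.} Indeed, the lift of a compact subarc of $\sigma_x$ cannot meet $\nu$, $\gamma$, or $T_{l+1}$ for large $l$. So it stays in the bounded domain $Q_l$ until it meets $T_{k+1}$, and by (b) it cannot reach a preimage of $T_0$ before that.
\end{itemize}

Fix a regular $x$, and let $w_l$ be the first parameter at which $T_l$ meets $\sigma_x$. By (F3) we have $w_l\to\infty$, so $w_{l+1}>w_l$ for infinitely many $l$. For these $l$, the points $\zeta_l=T_{l+1}(w_l)$ satisfy, in $\HH$,
\begin{equation}\label{eq:zeta}
T_{l+1}([0,w_l])\subset\{|\zeta|<x\},\qquad G(\zeta_l)=T_l(w_l)\in\sigma_x,\qquad G(\zeta_l)\to x.
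\end{equation}
Choose a regular $y>x$ with $f(e_y)\neq e_x$. Since $f(e_y)\in L$, we have $f(e_y)\notin\overline\sigma_x\cup T_0$. Let $\nu$ be the part of $\sigma_y$ after its last intersection with $T_{k+1}$, where $k$ is so large that (b) applies. By \eqref{eq:zeta}, $\zeta_l\in Q(\nu)$ for $l>k$.

For large $l$, the part of $\sigma_x$ between $f(\zeta_l)$ and $e_x$ avoids $T_k$. By (c), the lift of $\sigma_x$ through $\zeta_l$ runs from $T_{k+1}$ to a limit, which is $\infty$ or a preimage of $e_x$. By (b), at most one of these lifts has its limit in $V$, and such a lift contains only finitely many $\zeta_l$. Hence there is a crosscut $\nu'$ of $V_{k+1}$, from $T_{k+1}$ to a point $x'\in[0,y]$, which is mapped by $f$ onto a terminal part of $\sigma_x$.

Apply (a) to $\nu'$, and to its parts after the last intersections with $T_{l+1}$ for large $l$. We see that, for every $j$, a neighbourhood of $[0,x')$ in $\HH$ is mapped by $f$ into $V_j$. By the reflection principle, $G$ extends meromorphically across $(0,x')$ and maps this interval into $[0,\infty]$. It is locally injective and increasing there, because it preserves the upper half-plane. So it omits the endpoints $0$ and $\infty$.

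Next we show that $x'$ can be made arbitrarily large. Given a regular $y_1$, take a terminal part $\nu_1$ of $\sigma_{y_1}$ which is a crosscut of some $V_{k_1+1}$, such that $f(\nu_1)\cap T_0=\emptyset$. By \eqref{eq:far}, there is a regular $x_1$ such that $\overline\sigma_{x_1}$ avoids the images under $f$ of $\nu_1$ and of the arc of $T_{k_1+1}$ preceding $\nu_1$. By (c), the domain $Q(\nu_1)$ contains no preimage of a point of $\sigma_{x_1}$. Thus for $x=x_1$ the crosscut $\nu'$ avoids $Q(\nu_1)$, and $x'\ge y_1$. This proves the first assertion.

Fix one such pair $y_1,x_1$. A small half-disc in $\HH$ centred at $0$ is mapped by $G$ into $\HH\setminus\sigma_{x_1}$, and in fact into $\{|\zeta|<x_1\}$, since $f(\gamma(s-1))=\gamma(s)$. So for every regular $x>x_1$ the points $\zeta_l$ in \eqref{eq:zeta} accumulate at some $t\in(0,x]$, and $G(x)\ge G(t)=x$. By continuity, $G(x)\ge x$ for all $x>x_1$.

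Finally, suppose that $G(\xi)=\xi$ for some $\xi>x_1$. As $G$ is not the identity, $\xi$ is a parabolic fixed point which attracts the nearby real points on its left. Hence all iterates of some half-disc centred on $(0,\infty)$ stay in $\HH$. But this half-disc meets $T_l$ for large $l$, and $f^l(T_l)=T_0$ is disjoint from $V$. This contradiction shows that any $x_*>x_1$ has the required property.
\end{proof}

By Lemma~\ref{lem:G}, we have $G^n(x)\to\infty$ for $x\ge x_*$. Also, $f(e_x)=e_{G(x)}$ if both $x$ and $G(x)$ are regular. It does not yet follow that $e_x$ escapes, since $V$ may have infinitely many fjords reaching back to a bounded part of the plane. We now locate their entrances. Fix $R$ such that $\gamma\subset\D(0,R)$.

\begin{lem}\label{lem:D}
There exist a bounded Jordan domain $D\supset\overline{\D(0,2R)}$, a closed arc $c\subset\bd D$ and $k_0\ge1$ such that
\[
f(c)\cap(\overline D\cup T_0)=\emptyset\qquad\text{and}\qquad V_k\cap\bd N_k\subset c\quad\text{for }k\ge k_0,
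\]
where $N_k$ is the component of $V_k\setminus\overline D$ containing the points of $\Omega_k$ near infinity.
\end{lem}

\begin{proof}
Take $h>2R$ such that $f$ has no fixed point of modulus $h$. Let $t_k$ be the last parameter with $|T_k(t_k)|=h$, and put $z_k=T_k(t_k)$ and $\tau_k=T_k([t_k,\infty))$. Let $\Sigma_k$ be the component of $\{|z|>h\}\setminus(\tau_k\cup\tau_{k+1})$ which coincides with $\Omega_k$ near infinity. It is bounded by $\tau_k$, $\tau_{k+1}$ and a circular arc $c_k$. No $\Sigma_k$ meets any $\tau_i$, so these domains are pairwise disjoint. Hence the arcs $c_k$ follow one another without overlapping, and they converge to a point $z_*\in L$.

By (F3) we have $t_k\to\infty$. So for infinitely many $k$ we have $t_{k+1}>t_k$, and then $|f(z_{k+1})|=|T_k(t_{k+1})|>h$. Therefore $|f(z_*)|\ge h$. Also $f(z_*)\ne z_*$, and $f(z_*)\notin T_0$ because $f(z_*)\in L$. If $|f(z_*)|>h$, put $D=\D(0,h)$. Otherwise, obtain $D$ from $\D(0,h)$ by removing a small closed disc centred at $f(z_*)$. For large $k_0$, the arc $c=\{z_*\}\cup\bigcup_{k\ge k_0}c_k$ lies in $\bd D$ and has the first property.

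For $k\ge k_0$, consider the open set $\Sigma=\bigcup_{i\ge k}\Sigma_i\cup\bigcup_{i>k}(\tau_i\setminus\{z_i\})$. It is disjoint from $\overline D$, and its boundary lies in $\tau_k\cup c\cup L$. Hence $N_k\subset\Sigma$, and $V_k\cap\bd N_k\subset V_k\cap\bd\Sigma\subset c$.
\end{proof}

Let $k\ge k_0$. The set $V_k\cap\bd N_k$ is a union of crosscuts of $V_k$, which we call \emph{mouths}. Each mouth cuts off from $V_k$ a domain disjoint from $N_k$. These domains are pairwise disjoint and, together with the mouths and $N_k$, they cover $V_k$. Since $\gamma\subset D$, they are of three kinds:
\begin{itemize}
\item one domain adjacent to $\gamma$, whose mouth $m_k$ joins $T_k$ to a point $b_k\in(0,\infty)$,
\item domains whose mouths have both ends on $T_k$,
\item domains whose mouths end at two points $u<u'$ of $(0,\infty)$.
\end{itemize}
A domain of the last kind is called a \emph{$k$-fjord} with \emph{base} $[u,u']$. As $N_{k+1}\subset N_k$, the sequence $b_k$ is non-decreasing.

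Let $F$ denote the inverse of $G$, defined near $(G(x_*),\infty)$. The following lemma is the key step.

\begin{lem}\label{lem:fjord}
Suppose that $b_j\to\infty$, and fix $k\ge k_0$ with $b_k>G(x_*)$. Let $\Phi$ be a $k$-fjord with mouth $m$ and base $[u,u']$, where $u>G(b_k)$. Then $F$ extends to a univalent branch of $f^{-1}$ on $\Phi\cup m$, whose image lies in a $k$-fjord.
\end{lem}

\begin{proof}
Consider the open set
\[
W=\{z\in V_k: f(z)\notin\overline D\cup T_0\}.
\]
By Lemma~\ref{lem:D}, it contains all mouths of $V_j$ for $j\ge k$. Note that $\overline D\cup T_0$ is connected and unbounded.

\medskip
\noindent\emph{Step $1$: a large component of $W$.}
For $j\ge k$, let $\pi_j$ be a simple curve in $N_j$ which starts at $b_j$, first runs alongside $m_j$, and finally tends to infinity within $\Omega_j$. Its initial part is lifted by $F$. By Lemma~\ref{lem:lift}, we may assume that this lift extends to a lift $\pi_j'$ of the whole curve under $f$.

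By \eqref{eq:bd}, $f(\bd V_{j+1})$ is disjoint from $V_j$, so $\pi'_j\subset V_{j+1}\cap W$. A tail of $\pi_j'$ avoids all the curves $T_i$, so it tends to infinity within a single domain $\Omega_i$, and therefore ends at $\infty$. Since $\pi_j'$ starts at $F(b_j)<b_j\le b_{j+1}$, it crosses both $m_j$ and $m_{j+1}$. Consequently, a single component $W_0$ of $W$ contains $m_j$ and $\pi_j'$ for all $j\ge k$.

\medskip
\noindent\emph{Step $2$: the fjord can be pulled back.}
Fix $j$ with $b_j>u'$. By Step~1, there is a crosscut $\nu\subset W_0$ of $\HH$ from $F(b_k)$ to $F(b_j)$ which coincides with $\pi_k'$ and $\pi_j'$ near its ends. Let $Q$ be the domain between $\nu$ and the real axis. We claim that every $y\in m$ has exactly one preimage in $Q$, counted with multiplicity.

Cut $Q$ by a horizontal crosscut $\beta$ at a small height, joining the two end parts of $\nu$, and let $Q_\beta$ be the upper part. These are Jordan domains, relatively compact in $V$, which exhaust $Q$ as the height tends to zero. The curve $f(\bd Q_\beta)$ consists of the arc $G(\beta)$, whose endpoints lie in $N_k$, and of a path avoiding $\overline D\cup T_0$. If we replace this path by a path in $N_k$ with the same endpoints, the winding numbers about the points of $\overline D$ do not change. The new closed curve lies in $V$. If the height is small, it winds exactly once about $y$, because $y$ can be joined to $(u,u')$ by a path in $\Phi$ which crosses $G(\beta)$ once. The claim now follows from the argument principle.

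Thus $m$ has a unique lift $m'$ in $Q$. Near both ends it coincides with $F(m)$, so it is a crosscut from $F(u)$ to $F(u')$. Let $\Phi'$ be the domain between $m'$ and the real axis. After cutting off a thin layer along the real axis as above, we get a Jordan domain on whose boundary $f$ is injective. Hence $f$ maps $\Phi'$ conformally onto $\Phi$, and the inverse extends $F$.

\medskip
\noindent\emph{Step $3$: the preimage lies in a fjord.}
By Step~1, there is also a crosscut $\nu^*\subset W_0$ from $b_k$ to $b_j$ which coincides with $m_k$ and $m_j$ near its ends. It lands at two points of $c$. Close it along $c$ to a curve $\ell$ in the plane. Then $f(\ell)$ avoids $\overline D\cup T_0$.

Let $z\in N_k$ lie between $\nu^*$ and the real axis. A curve in $N_k$ from $z$ to infinity, with a tail in $\Omega_k$, avoids $c$ and has intersection number $\pm1$ with $\nu^*$. So $z$ lies in a bounded component of $\C\setminus\ell$. The image of this component is a bounded open set with boundary in $f(\ell)$, so it is disjoint from $\overline D\cup T_0$. Thus $f(z)\notin\overline D$.

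We have $f(m')\subset\overline D$ and $b_k<F(u)<b_j$. So the part of $m'$ near $F(u)$ lies in $V_k\setminus N_k$. Moreover, $m'$ avoids the mouths, which lie in $W$, and it avoids $T_k$, since $f(m')\subset V_k$. Hence $m'$ lies in one of the domains cut off by the mouths of $V_k$. As $F(u)>b_k$, this domain is a $k$-fjord, and it contains $\Phi'$ as well.
\end{proof}

\begin{proof}[Proof of Theorem~\rm D]
It suffices to show that, for every large $R$ and almost every $x>x_*$, the orbit of $e_x$ visits $\D(0,R)$ only finitely many times.

Fix $k\ge k_0$. Suppose that $f^n(e_x)\in\D(0,R)$ and $G^n(x)>b_k$. Then $f^n$ maps a terminal part of $\sigma_x$ to a curve in $V_k\cap D$ ending at $G^n(x)$. This curve lies in a $k$-fjord, whose base contains $G^n(x)$.

\medskip
\noindent\emph{Case $1$: $b=\sup_j b_j<\infty$.}
Then no $k$-fjord has a point $t>b$ in the interior of its base. Otherwise, for large $j$, the fjord would contain a crosscut of $V_j$ from $T_j$ to $t$. This crosscut would separate $b_j$ from $\infty$, although they are joined within $N_j\subset N_k$. Since $G^n(x)\to\infty$, the assertion follows.

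\medskip
\noindent\emph{Case $2$: $b_j\to\infty$.}
Take $k$ as in Lemma~\ref{lem:fjord}. At most two bases contain $G(b_k)$, so there is $X>G(b_k)$ such that the lemma applies to every $k$-fjord whose base meets $[X,\infty)$. If $\Phi$ is such a fjord, with base $[u,u']$, then $F(\Phi)$ lies in a different fjord, because $F(u)<u$. Hence $F(u')\le u$. It follows that $[u,u']$ meets at most two of the intervals $G^n(I)$, where $I=[X,G(X))$ and $n\ge0$. If it meets $G^n(I)$, then $n$ applications of Lemma~\ref{lem:fjord} show that $F^n$ extends univalently to $\Phi$ and its mouth $m$.

Let $E(\Phi,n)$ be the set of regular $x\in I$ such that $f^n(e_x)\in\D(0,R)$ and a terminal part of $\sigma_x$ lies in $F^n(\Phi)$. For such $x$, the semicircle $\sigma_x$ enters $F^n(\Phi)$ through $F^n(m)$, and $m\subset\bd D$. So the image of $\sigma_x\cap F^n(\Phi\cap D)$ under $f^n\circ\chi$ has Euclidean length at least $R$. The Cauchy--Schwarz inequality and integration in polar coordinates give
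\[
R^2\,|E(\Phi,n)|\le\pi\, G(X)\area(\Phi\cap D),
\]
where $|\cdot|$ is the Lebesgue measure and the area is taken in the dynamical plane. The fjords are pairwise disjoint, and each of them occurs for at most two values of $n$. Therefore
\[
\sum_{n=0}^\infty\big|\{x\in I:f^n(e_x)\in\D(0,R)\}\big|\le\frac{2\pi\, G(X)\area D}{R^2}<\infty.
\]
By the Borel--Cantelli Lemma, the assertion holds for almost every $x\in I$. The images and preimages of $I$ under the analytic map $G$ cover $(x_*,\infty)$, so it holds for almost every $x>x_*$.
\end{proof}

\section{Proof of Theorems~A and~B}\label{sec:AB}

To attach a fan to $U$ we need a periodic point in $\bd U$. Such points were constructed by Przytycki and Zdunik \cite{PZ} for rational maps, and in \cite{JF,Jov1} for transcendental maps under conditions on the postsingular set. We follow the coding tree method of \cite{PZ}. To keep away from infinity, we prune the tree by a counting argument for forbidden words, as in \cite{Mil}.

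\begin{lem}\label{lem:periodic}
Let $U$ be an invariant Fatou component on which $f$ is not injective. Then there exist $n\ge1$, a repelling fixed point $a$ of $f^n$, and a curve in $U$ landing at $a$ which is mapped into itself by the branch of $f^{-n}$ fixing $a$.
\end{lem}

\begin{proof}
\emph{Step $1$: the tree.}
Take a small disc $D_0\subset U$ and two branches $h_1,h_2:D_0\to U$ of $f^{-1}$ such that $D_0$, $h_1(D_0)$, $h_2(D_0)$ are pairwise disjoint. Shrinking $D_0$, choose smooth isotopies $\delta_i:D_0\times[0,1]\to U$ from the identity to $h_i$, with bounded derivatives and with the Jacobians of $\delta_i(\cdot,t)$ bounded away from zero.

For $z\in D_0$ and words $w=w_1\dots w_n$ in the letters $1,2$, define vertices $z_w$ and edges $\varepsilon_w$ inductively. Put $z_\emptyset=z$. Let $\varepsilon_w$ be the lift of $\delta_{w_n}(z,\cdot)$ under $f^{n-1}$ starting at $z_{w_1\dots w_{n-1}}$, and let $z_w$ be its endpoint. Then $\varepsilon_w\subset U$ and $f\circ\varepsilon_w=\varepsilon_{w_2\dots w_n}$ for $n\ge2$. For almost every $z$, the two paths $\delta_i(z,\cdot)$ avoid the critical values of all iterates. Then each lift is unique and either exists or runs off to infinity, and distinct words of the same length give distinct vertices.

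Fix a complete conformal metric $\rho$ on $\C$ of finite area, for instance $|dz|/((|z|+2)\log(|z|+2))$. For fixed $n$, $t$ and $w_n$, the map $(z,w)\mapsto\varepsilon_w(t)$ is injective where defined. A change of variables and the Cauchy--Schwarz inequality give
\[
\int_{D_0}\sum_{|w|=n}\operatorname{length}_\rho(\varepsilon_w)^2\,d\!\area(z)\le C,
\]
with $C$ independent of $n$. By induction on $n$ and the completeness of $\rho$, the whole tree exists for almost every $z$. We fix such a $z$ for which also $\sum_n n^{-2}\sum_{|w|=n}\operatorname{length}_\rho(\varepsilon_w)^2<\infty$.

\medskip
\noindent\emph{Step $2$: a bounded subtree.}
Let $\theta=9/10$, and call a word $w$ \emph{bad} if $\operatorname{length}_\rho(\varepsilon_w)>K\theta^{|w|}$. The number $B_n$ of bad words of length $n$ is $O(K^{-2}n^2\theta^{-2n})$. So for large $K$ we have $\sum_nB_n(2/3)^{n-1}\le1/2$. Let $A_n$ be the number of words of length $n$ with no bad subword. Then $A_0=1$ and, by induction,
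\[
A_{n+1}\ge2A_n-\sum_{m=1}^{n+1}B_mA_{n+1-m}\ge\Big(2-\sum_mB_m(2/3)^{m-1}\Big)A_n\ge\tfrac32A_n .
\]
Hence the set $X$ of infinite sequences with no bad subword is non-empty. It is compact and invariant under the shift $S$.

The branches of the tree given by sequences $\alpha\in X$ have uniformly bounded $\rho$-length, so they lie in a compact subset of $\C$. Their $n$-th edges have Euclidean length $O(\theta^n)$. Thus they converge uniformly to points $x(\alpha)$, the map $x$ is continuous, and $f\circ x=x\circ S$. The iterate $f^n$ maps the $(n+1)$-th edge of a branch onto one of two fixed non-constant paths. Therefore
\[
\prod_{j=0}^{n-1}\big(|f'(x(S^j\alpha))|+C\theta^{n-j}\big)\ge C^{-1}\theta^{-n}
\]
for some $C>0$. Let $\mu$ be an ergodic invariant probability measure on $X$. By Birkhoff's Theorem, $\int\log(|f'\circ x|+\eta)\,d\mu\ge\log(1/\theta)$ for every $\eta>0$. Letting $\eta\to0$, we get $\int\log|f'\circ x|\,d\mu>0$.

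\medskip
\noindent\emph{Step $3$: closing.}
Apply Theorem~\ref{thm:pesin} to the natural extension of $(X,S,\mu)$. Choose a two-sided sequence $\alpha$ which satisfies its conclusion and is recurrent under $S^{-1}$, and put $D_1=\D(x(\alpha),r)$. Take $m$ such that all branches, from their $m$-th vertex on, stay within distance $r/4$ of their limits. There are arbitrarily large $n$ such that $\beta=S^{-n}\alpha$ satisfies $\beta_1\dots\beta_m=\alpha_1\dots\alpha_m$. Then $|x(\beta)-x(\alpha)|\le r/2$. So for large such $n$, the branch $F_n$ maps $D_1$ into a compact subset of $D_1$, and its iterates converge to a repelling fixed point $a$ of $f^n$.

The map $f^n$ sends the branch of $\beta$, from its $(m+n)$-th vertex on, to the branch of $\alpha$ from $v=z_{\alpha_1\dots\alpha_m}$ on. Since $F_n(x(\alpha))=x(\beta)$, we get $F_n(v)=z_{\beta_1\dots\beta_{m+n}}$. Hence the branch of $\beta$ contains a path $\delta\subset U\cap D_1$ from $v$ to $F_n(v)$, and $\bigcup_{j\ge0}F_n^j(\delta)$ is the required curve.
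\end{proof}

\begin{proof}[Proof of Theorem~\rm B]
Suppose first that neither $U$ nor $\C\setminus U$ contains a curve to infinity. Then $U$ is a basin, so it is disjoint from $A_R(f)$. If $\bd U$ were also disjoint from $A_R(f)$, then Theorem~\ref{thm:fast} and Lemma~\ref{lem:konig} would give a curve to infinity in $\C\setminus\overline U$. This proves the second assertion.

For the first one, we may assume that $U$ is invariant. By Theorem~\ref{thm:known}(c) and Makarov's Theorem, we may also assume that $f$ is not injective on $U$. We replace $f$ by the iterate from Lemma~\ref{lem:periodic}. By Theorem~D and Makarov's Theorem, it suffices to construct a fan such that all escaping points of $L$ which are accessible from $V$ lie in $\bd U$.

Let $\lambda=f'(a)$, and let $\Psi$ be the entire function with $\Psi(0)=a$, $\Psi'(0)=1$ and $\Psi(\lambda w)=f(\Psi(w))$. By Lemma~\ref{lem:periodic}, some component $\widetilde U$ of $\Psi^{-1}(U)$ satisfies $\lambda\widetilde U=\widetilde U$. It is simply connected, and its quotient is an essential annulus in the torus $(\C\setminus\{0\})/\lambda^\Z$, so this annulus has finite modulus. Hence there is a conformal map $\Theta$ from a horizontal strip, symmetric about $\R$, onto $\widetilde U$, with $\Theta(\zeta+1)=\lambda\Theta(\zeta)$. Put $\gamma(s)=\Psi(\Theta(s))$ for $s\in\R$, and $\gamma(-\infty)=a$.

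Choose $s_0<s_1<s_0+1$ and put $s_{n+2}=s_n+1$ for $n\in\Z$. For almost every choice, the limits of $\Theta$ at the ends of the vertical segments through the points $s_n$ exist and are finite, non-zero and distinct. Multiplying $\Theta$ by a negative power of $\lambda$, we may assume that $\Theta((-\infty,s_2])$ and the closures of the images of these segments, for $n\le2$, lie in a disc around $0$ on which $\Psi$ is univalent. From now on we restrict $\gamma$ to $[-\infty,s_2]$.

Fix one side of $\gamma$. For $n\le 2$, let $C_n$ be the image under $\Psi\circ\Theta$ of the half of the segment through $s_n$ on that side. Then $C_n$ joins $\gamma(s_n)$ to $\bd U$, and $f(C_{n-2})=C_n$. Let $H_n$ be the domain cut off from $U$ on that side by the crosscut $C_n\cup\gamma([s_n,s_{n+1}])\cup C_{n+1}$. The arcs $C_n$ land at distinct points and shrink to $a$ as $n\to-\infty$. So the curves $\varphi^{-1}(C_n)$ end at distinct points $\xi_n\in\bd\D$, and the domains $\varphi^{-1}(H_n)$ shrink to the endpoint $\xi$ of $\varphi^{-1}(\gamma)$.

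Fix $s_*\in(s_0,s_1)$. In each of the two cases below we choose a simple polygonal curve to infinity $T_0$, which starts at $\gamma(s_*)$ and enters $H_0$. By Lemma~\ref{lem:lift}, we may assume that it has a lift $\widetilde T$ under $\Psi$ starting at $\Theta(s_*)$. We put
\[
T_k=\Psi(\lambda^{-k}\widetilde T),\qquad k\ge0.
\]
These are simple curves to infinity which satisfy (F1) and (F3), and $T_k$ starts at $\gamma(s_*-k)$ and enters $H_{-2k}$. To obtain a fan along $\gamma$, truncated and reparametrized, it remains to check that the curves are disjoint and satisfy (F2) and (F4).

\medskip
\noindent\emph{Case $1$: $U$ contains a curve to infinity.}
The points $\varphi^{-1}(\gamma(s_*-n))$ converge to $\xi$, and their images under $g^n$ are all equal to one point of $\D$. So $\xi\in\mathcal J(g)$. The radial limit of $\varphi$ at $\xi$ is $a$. Hence, by Theorem~\ref{thm:known}(b), points with radial limit $\infty$ accumulate at $\xi$. Choosing the side of $\gamma$ and shifting the indices suitably, we may assume that $H_0$ contains a curve to infinity, and we take $T_0((0,\infty))\subset H_0$.

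The crosscut bounding $H_{-2k}$ is mapped by $f^k$ to the one bounding $H_0$, so $T_k((0,\infty))\subset H_{-2k}$. Thus the curves $T_k$ form a fan with $L\subset\bd U$.

\medskip
\noindent\emph{Case $2$: $U$ is a basin and $\C\setminus U$ contains a curve to infinity.}
Consider the closed set
\[
K=\gamma\cup\overline{H_1}\cup\overline{\textstyle\bigcup_{n<0}H_n}.
\]
Let $Z\subset H_0$ be the image under $\varphi$ of a small connected neighbourhood in $\D$ of a point of $\bd\D$ lying strictly between $\xi_0$ and $\xi_1$. By Theorem~C, we have $\overline Z\cap K=\emptyset$, and by Theorem~\ref{thm:known}(a), the set $Z$ is unbounded. So Lemma~\ref{lem:konig} allows us to choose $T_0$ which meets $K$ only at $T_0(0)$. This curve may leave $U$, but we show that its preimages are separated from one another by parts of $\overline U$.

Let $Y_j$ be the closure of the component of $f^{-j}(H_1)$ containing the points of $H_{1-2j}$ adjacent to $\gamma$. Then $Y_j\subset\overline{H_{1-2j}}\subset K$ and $f(Y_{j+1})\subset Y_j$. By Lemma~\ref{lem:lift}, $f^j(Y_j)$ is dense in $\overline{H_1}$, which is unbounded by Theorem~\ref{thm:known}(a). So $Y_j$ is unbounded. Put
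\[
\gamma_j=\gamma((s_{-2j},s_{1-2j})),\qquad \Gamma_j=Y_j\cup\gamma_j\cup Y_{j+1}.
\]
The arc $\gamma_j$ is a crosscut of a complementary component of the continuum $Y_j\cup Y_{j+1}\cup\{\infty\}$. Hence its two sides lie in different components of $\C\setminus\Gamma_j$. Call them $O_j$ (on the chosen side) and $O_j'$. The points of $U$ just on the other side of $\gamma$ form a connected set disjoint from $\Gamma_j$. So $O_j'$ contains all points of $\gamma\setminus\{a\}$ outside $\Gamma_j$.

For $k\le j$ we have $f^k(\Gamma_j)\subset K$, so $T_k((0,\infty))$ avoids $\Gamma_j$. It follows that
\[
T_j((0,\infty))\subset O_j,\qquad T_k\subset O_j'\quad\text{for }k<j.
\]
Also, $T_j$ avoids $a$, since $T_0$ does. Thus the curves are pairwise disjoint and (F2) holds. A small disc around a point of $\gamma\setminus\{a\}$ avoids $\Gamma_j$ for large $j$, so it lies in $O_j'$ and avoids $T_j$. Hence $L\cap\gamma=\{a\}$. The curve $T_1$ lies between $\Omega_0$ and $\Omega_1$, so it is disjoint from $L$. Therefore the curves $T_k$, $k\ge1$, form a fan.

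Finally, let a curve in the domain of this fan land at a point $e\in L\setminus\{a\}$. It meets $T_k$ for all large $k$, at points tending to $e$. Between $T_k$ and $T_{k+1}$ it has to cross $\Gamma_{k+1}$. As it avoids $\gamma$, it meets $Y_{k+1}\cup Y_{k+2}\subset\overline U$ there. So $e\in\overline U$. If $e$ escapes, then $e\notin U$, and hence $e\in\bd U$.
\end{proof}

\begin{proof}[Proof of Theorem~\rm A]
If $U$ is bounded and has period $p$, then $\bd U$ is a compact set invariant under $f^p$, so it contains no escaping point. If $U$ is unbounded, the assertion follows from Theorem~B.
\end{proof}

\end{document}
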